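\documentclass[reqno, 10pt, a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\KK}{\mathscr{K}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Griff}{{\rm Griff}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Wr}{{\rm Wr}}
\newcommand{\GP}{{\rm GP}}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{On the Griffiths group of hyperelliptic Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Jacobian of a very general hyperelliptic curve $C$ of odd genus $g = 2s + 1 \geq 3$ has a non-torsion Griffiths group. The cycles are explicit and non-tautological, and they lie in the $s$-th piece of the Beauville decomposition. For $g \geq 5$ the number of independent classes obtained is $(2g + 1)!!$ times a Catalan number. In every genus, the same method gives a non-torsion class on $C^{g + 2}$. As a consequence, the non-vanishing results of Ceresa in dimension $3$ and of Fakhruddin in dimension $5$ extend to Prym varieties of all odd dimensions $\geq 3$.
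\end{abstract}
\maketitle

\section*{\bf Introduction}

\noindent Let $C$ be a smooth projective complex curve of genus $g$, with Jacobian $J$. The classical homologically trivial cycles on $J$ and on the powers of $C$ are tautological: they are built from diagonals and the canonical class. Many of them are non-zero on a very general curve. Modulo rational equivalence, this was shown for the Faber-Pandharipande cycle by Green and Griffiths \cite{GG03} and again by Yin \cite{Yin13}, and for its higher analogues by Drakengren \cite{Dra26}. Modulo algebraic equivalence, there are the results of Ceresa \cite{Cer83}, Fakhruddin \cite{Fak96} and Voisin \cite{Voi13} on the Beauville components of $[C]$.

All of these cycles vanish when $C$ is hyperelliptic. In that case $[C]$ has a single Beauville component modulo algebraic equivalence \cite{CG93}, and the tautological ring of each $C^n$ injects into cohomology \cite{Tav14}. One may therefore ask whether homological and algebraic equivalence agree on the Jacobian, or on the powers, of a very general hyperelliptic curve. We obtain the following answer. Write $N_s := \frac{1}{s + 2}\binom{2s + 2}{s + 1}$.

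\medskip
\noindent {\it Theorem.} --- Let $C$ be a very general hyperelliptic curve of genus $g$.

\smallskip
\noindent (i) If $g = 2s + 1 \geq 3$, then $\Griff^c_{(s)}(J)_{\QQ} \neq 0$ for $s + 1 \leq c \leq g - 1$. For $g \geq 5$, each of these spaces has dimension at least $(2g + 1)!! \cdot N_s$.

\smallskip
\noindent (ii) For every $g \geq 1$, we have $\Griff_1(C^{g + 2})_{\QQ} \neq 0$.
\medskip

Except for $g = 3$ in (i) and $g = 1$ in (ii), the cycles lie in the kernel of the Abel-Jacobi map. (For the cube of a general elliptic curve, see Schoen \cite{Sch00}.) We know of no earlier non-torsion class on these varieties in large genus. The case of Jacobians of even genus remains open.

The cycles in (i) come from limits of Beauville's special subvarieties \cite{Bea82}. Recall that if $\widetilde{D} \to D$ is an \'etale double cover, the divisors on $\widetilde{D}$ above a linear system on $D$ form two families $V_0$ and $V_1$, which map to translates of the Prym variety. Arap \cite{Ara12} showed, under certain hypotheses, that $V_0$ and $V_1$ are algebraically equivalent when the Brill-Noether number is positive. We settle the case of pencils with Brill-Noether number zero.

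\medskip
\noindent {\it Corollary.} --- Let $\widetilde{D} \to D$ be a very general connected \'etale double cover of a curve of genus $2s + 2 \geq 4$. For each of the $N_s$ pencils of degree $s + 2$ on $D$, the class $[V_0] - [V_1]$ is non-torsion in the Griffiths group of the Prym variety. For $s \geq 2$ these $N_s$ classes are linearly independent.
\medskip

For $s = 1$, the trigonal construction turns this into Ceresa's theorem in genus $3$. For $s = 2$, the $V_i$ are Abel-Prym curves on a very general Abelian fivefold, which were studied by Fakhruddin \cite{Fak96} and by Arap and Varley \cite{AV12}. The proof of the theorem has three steps.

\medskip
\noindent {\it Step 1: the cycles and an invariant.} --- We view $C^n$ as a cover of $\PP^n$. There are finitely many lines of a certain type over which an intermediate double cover splits, and the difference of the two halves is a $1$-cycle $Z$ on $C^n$. We embed the relevant part of the de Rham complex of $C^n$ in a complex of sums of line bundles on $\PP^n$. Enough of these are acyclic that the cycle class reduces to a single vector $\delta(Z)$, which depends only on the algebraic equivalence class of $Z$.

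\medskip
\noindent {\it Step 2: a degeneration argument.} --- Our lines are pencils on a singular rational curve. We let the pencil approach the Gieseker-Petri divisor, while $C$ stays smooth, and show that $\delta(Z)$ acquires a pole. The conditions needed for this are checked on one explicit pencil.

\medskip
\noindent {\it Step 3: independence.} --- The cycles are permuted up to sign by a Galois group. We prove that the resulting representation is a sum of distinct irreducible ones, one for each way of pairing the Weierstrass points.

\medskip
\noindent {\it A note on the method.} --- The idea that a vanishing theorem makes the class of a spread-out cycle sensitive to algebraic equivalence is Nori's \cite{Nor93}; see also \cite{Fak96} and \cite{Voi13}. Those arguments use the infinitesimal variation of Hodge structure. We use instead forms with logarithmic poles, in the sense of K.~Saito \cite{Sai80}, along a divisor which does not have normal crossings. The vector $\delta(Z)$ is an analogue of the inhomogeneous term of a Picard-Fuchs equation. Separating cycles by their ramification in moduli goes back to Clemens \cite{Cle83} and Nori \cite{Nor89}.

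\medskip
\noindent {\it Notation and conventions.} --- Chow groups and Griffiths groups have $\QQ$-coefficients from now on. The subscript $(s)$ refers to the part of $\CH^c(J)$ on which $[m]^*$ acts as $m^{2c - s}$. A complex point of a variety over $\overline{\QQ}$ is {\it generic} if it lies in no proper closed subset defined over $\overline{\QQ}$. We prove the theorem for every curve
\begin{equation*}
C \colon y^2 = F(x) = (x - b_1) \cdots (x - b_{2g + 2})
\end{equation*}
with $b_i \in \CC$ algebraically independent over $\QQ$. We write $R_m$ for the polynomials in $x$ of degree $\leq m$, viewed as binary forms of degree $m$. An effective divisor on $\PP^1$ is identified with its equation.

\medskip
\section{\bf The cycles and their invariant}
\medskip

\subsection{} \label{cases} Fix $n \geq 3$, and put $p := n - 1$ and $W := R_n$. The group $G := \{\pm 1\}^n \rtimes \mathfrak{S}_n$ acts on $C^n$, with quotient
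\begin{equation*}
\pi \colon C^n \to \PP^n = \PP(W), \quad (x_j, y_j)_j \mapsto v = \textstyle\prod_j (x - x_j).
\end{equation*}
Let $\epsilon \colon G \to \{\pm 1\}$ be the product of the $n$ signs. We treat two cases at once:
\begin{align*}
& \textrm{(A)} & g & = 2n - 3, & \chi & := \epsilon, & \Delta(v) & := \textstyle\prod_i v(b_i); \\
& \textrm{(B)} & g & = n - 2, & \chi & := \epsilon \cdot {\rm sgn}, & \Delta(v) & := {\rm disc}(v) \textstyle\prod_i v(b_i).
\end{align*}
In both cases $\Delta$ is a reduced form of degree $4p$ on $W$. For monic $v$ it is the square of $y_1 \cdots y_n$, resp.~of $y_1 \cdots y_n \prod_{i < j}(x_i - x_j)$. We write $\sqrt{\Delta}$ for the corresponding section of $\pi^*\OO(2p)$. Then $C^n/\ker\chi$ is the double cover of $\PP^n$ branched along $\Delta$, and
\begin{equation*}
(\pi_*\OO_{C^n})^{\chi} = \sqrt{\Delta} \cdot \OO(-2p).
\end{equation*}

\subsection{} Let $\Gr$ be the Grassmannian of pencils $L \subset W$. It has dimension $2p$ and degree $N := N_{n - 2}$. For $z \in \PP^2 = \PP(R_2)$, the pencils containing a non-zero multiple of $z$ form an irreducible hyperplane section $H_z \subset \Gr$. For $L = \langle u, v \rangle$, the divisors $z = x + x'$ with $L \in H_z$ form a plane curve $\Gamma_L$ of degree $p$, with equation
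\begin{equation*}
\big(u(x)v(x') - v(x)u(x')\big)/(x - x') = 0.
\end{equation*}
This equation determines $L$. On the conic $Q \subset \PP^2$ of double points, it cuts out the Wronskian $\Wr(L) = uv' - u'v \in R_{2p} \setminus \{0\}$. For generic $L$ the map $v/u$ has degree $n$ and simple branching, hence monodromy $\mathfrak{S}_n$. So $\Gamma_L$ and its preimage in $\PP^1 \times \PP^1$ are then integral.

\subsection{\it Lemma} \label{count} --- {\it Let each of $Y_1, \ldots, Y_{2p}$ be $\PP^2$ or $Q$, and let $I \subset \Gr \times \prod Y_l$ be defined by $L \in \bigcap H_{z_l}$. The fiber of $I$ over a generic point of $\prod Y_l$ consists of $N$ reduced points, each generic in $\Gr$. If at most one $Y_l$ is $Q$, then $I$ is irreducible, and it remains so after ordering the points of the other $z_l$.}

\begin{proof}
All fibers $\prod (\Gamma_L \cap Y_l)$ of $I \to \Gr$ have dimension $\sum (\dim Y_l - 1)$, and the generic one is reduced. Since $I$ is given by $2p$ equations, each of its components has dimension $\sum \dim Y_l$ and dominates $\Gr$. Moreover, the preimage of a proper closed subset of $\Gr$ is too small to dominate $\prod Y_l$. This gives the first claim. The second follows from the integrality statements above and the irreducibility of $\{(L, z) \in \Gr \times Q : L \in H_z\}$.
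\end{proof}

\subsection{} \label{defZ} In case (A), choose a partition of the $4p$ points $b_i$ into pairs $z_1, \ldots, z_{2p}$. In case (B), put $z_l := 2b_l$. Let $L$ be one of the $N$ pencils given by Lemma~\ref{count}, and let $\ell := \PP(L) \subset \PP^n$.

We have $\Delta|_L = \rho^2$ for a non-zero form $\rho$ of degree $2p$. In case (A), this is because $v(b)$ and $v(b')$ are proportional on $L$ for each pair $b + b'$. In case (B), the $b_i$ are the critical points of the pencil, so ${\rm disc}(v)$ and $\prod v(b_i)$ are proportional on $L$. Hence $\pi^{-1}(\ell)$ is the union of two curves $V^{\pm}$, on which $\sqrt{\Delta} = \pm\rho$. Define
\begin{equation*}
Z := [V^+] - [V^-] \in \CH^p(C^n)^{\chi}.
\end{equation*}
The $\chi$-part of the cohomology of $C^n$ lies in $H^1(C)^{\otimes n} \subset H^n(C^n)$. So $Z$ is homologically trivial, and it is Abel-Jacobi trivial when $n \geq 4$.

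Let $\sigma \colon C^n \to J$ be the sum map based at the Weierstrass point $(b_1, 0)$.

\subsection{\it Proposition} \label{jac} --- {\it In case {\rm (A)}, the map $\sigma_*$ sends $\CH^p(C^n)^{\chi}$ to $\CH^{g - 1}_{(n - 2)}(J)$, and it is injective modulo algebraic equivalence.}

\begin{proof}
With a Weierstrass base point, the projector onto $h_1(C)$ is $(1 - \iota)/2$, where $\iota$ is the hyperelliptic involution. So the $\chi$-part of the motive of $C^n$ is $S^n\big(h_1(C)\big)$. The sum map identifies this with the summand $h_n(J)$ of the motive of $J$, on which $[m]_*$ acts as $m^n$ ({\it cf.}~\cite{Kun94}). Thus $\sigma_*$ has a left inverse given by a correspondence.
\end{proof}

\subsection{} \label{forms} Choose an algebraically closed subfield $k \subset \CC$ containing $b_1, b_2, b_3$, such that $b_4, \ldots, b_{2g + 2}$ is a transcendence basis of $\CC$ over $k$. {\it All differential forms in the complexes below are relative to $k$.}

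A smooth complex variety $X$ is a limit of smooth $k$-varieties along \'etale maps. So there is a cycle class
\begin{equation*}
{\rm cl} \colon \CH^p(X) \to \HH^{2p}(X, \Omega_X^{\geq p}),
\end{equation*}
compatible with pull-backs. The class of a cycle lifts to cohomology with supports. For a smooth subvariety with local equations $h_1, \ldots, h_p$, this lift is given by the symbol $dh_1 \wedge \cdots \wedge dh_p/(h_1 \cdots h_p)$ in the $p$-th local cohomology sheaf of $\Omega_X^p$ ({\it cf.}~\cite{ElZ78}).

Put $P := R_{2g - 2 + n}$. For $A \in P$, define
\begin{equation*}
\eta_A := \sum_a \Res_{x = a}\Big(\frac{A\,dx}{Fv}\Big)\, da,
\end{equation*}
where $a$ runs through the roots $b_i$ and $x_j$ of $Fv$. This is a rational section of $\Omega^1_{\PP^n}(-1)$. Where $Fv$ has distinct roots, a basis of $P$ gives a basis of this bundle. Let $\KK^j$ be the sheaf on $\PP^n$ of those rational $j$-forms on $C^n$ that are sums of terms
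\begin{equation*}
h \sqrt{\Delta} \; \eta_{A_1} \wedge \cdots \wedge \eta_{A_j}, \textrm{ with } h \textrm{ a local section of } \OO(j - 2p).
\end{equation*}

\subsection{\it Lemma} \label{complex} --- {\it We have $\KK^j \simeq \bigwedge^j P \otimes \OO(j - 2p)$. Moreover $\KK^{\bullet}$ contains $(\pi_*\Omega^{\bullet}_{C^n})^{\chi}$, and it is stable under $d$ and under multiplication by regular forms on $\PP^n$.}

\begin{proof}
The first claim is clear. The form $\eta_A$ is the sum of the residues of the quadratic differential $A\,dx^2/(Fv)$, so the construction is invariant under ${\rm PGL}_2(k)$. It therefore suffices to work on the chart $U$ of monic polynomials.

For $m \geq 0$, let $\xi_m := x^m(x - b_1)(x - b_2)(x - b_3) \in k[x]$. Let $\partial_m$ be the $k$-derivation of $\CC(C^n)$ with $\partial_m a = \xi_m(a)$ for all roots $a$ of $Fv$. It commutes with $G$. It preserves the regular functions on $\pi^{-1}(U)$, because
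\begin{equation*}
\partial_m y_j = \frac{y_j}{2} \sum_i \frac{\xi_m(x_j) - \xi_m(b_i)}{x_j - b_i}.
\end{equation*}
The $k$-span of the $\partial_m$ is closed under brackets, as is that of the vector fields $\xi_m\,d/dx$.

Now $\eta_{x^l}(\partial_m)$ is the sum of the finite residues of $x^l\xi_m\,dx/(Fv)$. The coefficient of $dx$ here is $x^{l + m}$ divided by a monic polynomial of degree $q := \dim P$. So $\eta_{x^l}(\partial_m)$ is regular on $U$, equal to $0$ for $l + m < q - 1$, and equal to $1$ for $l + m = q - 1$. Hence the $\partial_m$ generate the $\OO(U)$-module dual to the one generated by the $\eta_A$. In other words, a $\chi$-isotypic rational form lies in $\KK^j(U)$ if and only if its values on the $\partial_m$ are regular on $\pi^{-1}(U)$. All the claims follow, the one about $d$ by Cartan's formula.
\end{proof}

\subsection{} The line bundles $\OO(-1), \ldots, \OO(-n)$ on $\PP^n$ have no cohomology. Therefore
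\begin{equation} \label{acyclic}
H^*(\PP^n, \KK^j) = 0 \quad \textrm{for } p - 1 \leq j \leq 2p - 1.
\end{equation}
It follows that $\HH^{2p}(\PP^n, \KK^{\geq p})$ is the space of closed forms in $H^0(\PP^n, \KK^{2p}) = \bigwedge^{2p} P$. Taking the $\chi$-part of the cycle class, we get a $\QQ$-linear map
\begin{equation*}
\delta \colon \CH^p(C^n) \to \HH^{2p}(\PP^n, \KK^{\geq p}) \subset \textstyle\bigwedge^{2p} P.
\end{equation*}

\subsection{\it Proposition} \label{alg} --- {\it The map $\delta$ vanishes on algebraically trivial cycles.}

\begin{proof}
Let $T$ be a smooth connected projective curve, and let ${\rm pr} \colon \PP^n \times T \to \PP^n$ be the projection. For a local coordinate $\tau$ on $T$, put
\begin{equation*}
\KK_T^j := {\rm pr}^*\KK^j \oplus \big(d\tau \wedge {\rm pr}^*\KK^{j - 1}\big).
\end{equation*}
By Lemma~\ref{complex}, this is independent of $\tau$. It defines a complex containing the $\chi$-part of the de Rham complex of $C^n \times T$. Restriction to any point of $T$ maps $\KK_T^{\bullet}$ to $\KK^{\bullet}$, and this is a left inverse of ${\rm pr}^*$. There are exact sequences
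\begin{equation*}
0 \to \KK^j \boxtimes \OO_T \to \KK_T^j \to \KK^{j - 1} \boxtimes \Omega^1_{T/\CC} \to 0.
\end{equation*}
By (\ref{acyclic}), the sheaf $\KK_T^j$ has no cohomology for $p \leq j \leq 2p - 1$, and $H^0(\KK_T^{2p}) = H^0(\KK^{2p})$. Hence
\begin{equation*}
{\rm pr}^* \colon \HH^{2p}(\PP^n, \KK^{\geq p}) \to \HH^{2p}(\PP^n \times T, \KK_T^{\geq p})
\end{equation*}
is an isomorphism. So for any codimension $p$ cycle on $C^n \times T$, all its fibers over $T$ have the same image under $\delta$.
\end{proof}

\medskip
\section{\bf Degeneration to the Gieseker-Petri divisor}
\medskip

\subsection{} Let $z_1, \ldots, z_{2p}$ be disjoint effective divisors of degree $2$ on $\PP^1$. Contracting each of them to a node or a cusp gives a curve $D$ of arithmetic genus $2p$. A base point free pencil $L \in \bigcap H_{z_l}$ defines a map $D \to \PP^1$ of degree $n$. Let $\MM$ be the pull-back of $\OO(1)$, so that $L \subset H^0(\MM) \subset W$.

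Put $\Pi := \prod z_l \in R_{4p}$. We identify $H^0(\omega_D \otimes \MM^{-i})$ with the space of $a \in R_{4p - 2 - in}$ such that, for all $v \in L$, the form $av^i\,dx/\Pi$ has total residue zero along each $z_l$. By Riemann-Roch,
\begin{equation} \label{rr}
h^0(\omega_D \otimes \MM^{-1}) = h^0(\MM) + p - 2 \geq p.
\end{equation}
Now return to the data of Section~\ref{defZ}. Put $\kappa := \Wr(L)$ in case (A) and $\kappa := 1$ in case (B), and let
\begin{equation*}
P_L := \kappa \cdot H^0(\omega_D \otimes \MM^{-1}) \subset P.
\end{equation*}
We extend $A \mapsto \eta_A$ linearly over functions. For $\phi \in R_{2g - 2}$ we then have
\begin{equation} \label{base}
\eta_{\phi v} = \sum_{i \geq 4} \frac{\phi(b_i)}{F'(b_i)}\, db_i.
\end{equation}

\subsection{\it Lemma} \label{conormal} --- {\it We have $\dim P_L = p$, and the forms $\eta_A$ with $A \in P_L$ span the conormal space of $\ell$ at its generic point. Moreover $H^0(\omega_D \otimes \MM^{-2}) = 0$.}

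\begin{proof}
Let $v$ be the generic member of $L$, let $u \in L$ be general, and put $f := v/u$. Take $A = \kappa a \in P_L$, and put $\zeta := au\,dx/\Pi \in H^0(\omega_D)$. In both cases $\kappa/F$ is proportional to $\Wr(L)/\Pi$. So, up to a factor independent of $x$,
\begin{equation*}
\frac{A\,dx}{Fv} = \frac{f'}{f}\,\zeta.
\end{equation*}
Let $r_c$ be the residue of the right hand side at a root $c$ of $Fv$. We must show that $\sum r_c\,\partial c = 0$ for every $k$-derivation $\partial$ of an algebraic closure of $\CC(\ell)$.

Let $\dot{f}$ be obtained by applying $\partial$ to $f$ with $x$ held fixed. The form $(\dot{f}/f)\,\zeta$ has poles only at the roots of $Fv$, and its residues are as follows.
\begin{itemize}
\item At $x_j$ the residue is $-r_{x_j}\,\partial x_j$, since $\dot{f}(x_j) = -f'(x_j)\,\partial x_j$.
\item At a branch $b$ of a node it is $-r_b\,\partial b + \Res_b(\zeta)\,\partial\big(f(b)\big)/f(b)$. The last terms cancel for the two branches.
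\item At a cusp $b$ we have $\zeta = \big(\gamma(x - b)^{-2} + O(1)\big)dx$ for some $\gamma$, and $f'(b) = 0$. The residue is $\gamma\dot{f}'(b)/f(b) = -\gamma f''(b)\,\partial b/f(b) = -r_b\,\partial b$.
\end{itemize}
By the residue theorem, $\eta_A$ is conormal to $\ell$. The conormal space has dimension $p$, so (\ref{rr}) gives the first claim.

If $\psi$ is a section of $\omega_D \otimes \MM^{-2}$, then $\phi := \kappa\psi \in R_{2g - 2}$ satisfies $\phi L \subset P_L$. So (\ref{base}) vanishes on $\ell$. Then $\phi$ has $2g - 1$ roots, and $\psi = 0$.
\end{proof}

\subsection{} \label{local} Choose a basis $w_1, \ldots, w_p, u_0, u_1$ of $W$ with $u_0, u_1 \in L$, and write $v = \sum h_iw_i + \lambda_0u_0 + \lambda_1u_1$. The class of $Z$ with supports lies in $\HH^{2p}_{\ell}(\KK^{\geq p}) \subset H^p_{\ell}(\KK^p)$. At the generic point of $\ell$ it is
\begin{equation*}
\frac{\sqrt{\Delta}}{\rho} \cdot \frac{dh_1 \wedge \cdots \wedge dh_p}{h_1 \cdots h_p}.
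\end{equation*}
On the other hand, $H^p_{\ell}(\KK^p)$ is the part of degree $-p$ in $\bigwedge^p P \otimes H^p_{(h)}\big(\CC[h, \lambda]\big)$, a module which is free over $\CC[\lambda]$. Our class is killed by all the $h_i$, so it equals $e/(h_1 \cdots h_p)$ for some $e \in \bigwedge^p P$. By Lemma~\ref{conormal}, we have $e = c\,A_1 \wedge \cdots \wedge A_p$ with $c \in \CC^*$, where the $A_i$ form a basis of $P_L$. Evaluating on the normal vectors $w_j$ at a general $v \in L$, we find
\begin{equation} \label{constant}
c^{-1} = \rho(v)\det\big(\langle A_i, w_j \rangle_v\big), \quad \textrm{where } \langle A, w \rangle_v := -\sum_{v(a) = 0} \frac{A(a)w(a)}{F(a)v'(a)^2}.
\end{equation}

To pass from $e$ to $\delta(Z)$, put $h_S := \prod_{i \in S} h_i$ and $U_S := \{h_S \neq 0\}$ for $S \subset \{1, \ldots, p\}$. For $j \geq p$, let
\begin{equation*}
\mathscr{C}^{q, j} := \bigoplus_{|S| = q} \KK^j(U_S) = \bigoplus_{|S| = q} \textstyle\bigwedge^j P \otimes \CC[h, \lambda, h_S^{-1}]_{j - 2p}.
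\end{equation*}
These $\KK^j$ have no higher cohomology on any $U_S$, including $U_{\emptyset} = \PP^n$. So this double complex computes $\HH^*_{\ell}(\KK^{\geq p})$, and the projection to $q = 0$ forgets the supports. The \v{C}ech differential $\check{\partial}$ is exact for $q < p$, with free cokernel for $q = p$. This remains true with $\CC$ replaced by any ring.

Since the class of $Z$ is closed, we can solve successively
\begin{equation} \label{zigzag}
\alpha_0 = \frac{e}{h_1 \cdots h_p}, \qquad \check{\partial}\alpha_{i + 1} = d\alpha_i, \qquad \alpha_i \in \mathscr{C}^{p - i, p + i}.
\end{equation}
Every solution has $\alpha_p = \pm\delta(Z)$. We shall compute the leading term of $\alpha_p$ at the following valuation. A bar denotes reduction to the residue field.

\subsection{\it Lemma} \label{test} --- {\it There are a finite extension $E \subset \CC$ of $k(b) := k(b_4, \ldots, b_{2g + 2})$, over which $L$ and $\rho$ are defined, and a discrete valuation $\nu$ of $E$ with the following properties.}

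\smallskip
\noindent (i) {\it It lies over a prime divisor $t = 0$ of ${\rm Spec}\,k[b]$, and the $\bar{b}_i$ are distinct.}

\smallskip
\noindent (ii) {\it The pencil $\bar{L}$ is base point free, and $H^0(\bar{\MM}) = \bar{L}$.}

\smallskip
\noindent (iii) {\it The line bundle $\omega_{\bar{D}} \otimes \bar{\MM}^{-2}$ has non-zero sections, and none of them vanishes at a singular point of $\bar{D}$.}

\begin{proof}
Take $I$ as in Lemma~\ref{count}, with all $Y_l = \PP^2$. Let $I^{\circ} \subset I$ be the open subset where
\begin{itemize}
\item the $z_l$ are disjoint and $I \to (\PP^2)^{2p}$ is quasi-finite;
\item $L$ is base point free and $H^0(\MM) = L$;
\item no non-zero section of $\omega_D \otimes \MM^{-2}$ vanishes at a singular point.
\end{itemize}
Let $\GP \subset I^{\circ}$ be the locus where $H^0(\omega_D \otimes \MM^{-2}) \neq 0$. By the base point free pencil trick, it is the degeneracy locus of the Petri map $L \otimes H^0(\omega_D \otimes \MM^{-1}) \to H^0(\omega_D)$. Both sides have rank $2p$, so $\GP$ is locally given by one equation.

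We first exhibit a point of $\GP$. Let $L_0$ be spanned by the coprime polynomials
\begin{equation*}
u = x^{n - 1} + n - 2, \qquad v = x^n - nx.
\end{equation*}
Its Wronskian $F_0 = x^{2p} + 2n(n - 2)x^p - n(n - 2)$ has $2p$ distinct non-zero roots, none of which is a root of $u$. Put cusps at these roots. The pencils through these cusps form a fiber of the Wronski map $\Gr \to \PP(R_{2p})$. This map is finite, being an everywhere defined linear projection. If $w \in H^0(\MM)$, then $uw' - u'w$ is a scalar multiple of $F_0$, so $w \in L_0$. The identity
\begin{equation*}
\Big(\frac{x^{n - 2}}{F_0}\Big)' = -n\,\frac{x^{n - 3}u^2}{F_0^2}
\end{equation*}
shows that $x^{n - 3}$ is a section of $\omega_D \otimes \MM^{-2}$. It vanishes at no cusp. For any other section $\psi \in R_{2n - 6}$, the function $\psi/x^{n - 3}$ is then regular on $D$ near the cusps. So $x\psi' - (n - 3)\psi$ has $2n - 2$ roots and is zero, and $\psi$ is proportional to $x^{n - 3}$. Thus $L_0$ gives a point of $\GP$.

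In case (B), the pairs $(b, L)$ with distinct $b_i$ form an $\mathfrak{S}_{2p}$-torsor over an open subset of $\Gr$ containing $L_0$. So $\GP$ meets every component of this variety. It contains none of them, by Lemma~\ref{conormal}. Hence it cuts out a non-empty divisor on each.

For case (A), the same two facts show that $\GP$ is a non-empty divisor in $I^{\circ}$. For each $l$, the divisor $\{z_l \in Q\} \subset I^{\circ}$ is irreducible by Lemma~\ref{count}. It is not contained in $\GP$, by case (B). So $\GP$ meets the locus where all $z_l$ are reduced, and we pull it back to the cover obtained by ordering their points.

In both cases $(b, L)$ is a generic point of a variety, quasi-finite over the space of $2g + 2$ distinct points, on which $\GP$ is a non-empty divisor. This divisor is invariant under ${\rm PGL}_2$. So each of its components dominates the space of triples $(b_1, b_2, b_3)$ and lies in no $\{b_i = \infty\}$. Take the fiber over the $k$-point $(b_1, b_2, b_3)$, normalize it in $E := k(b, L, \rho)$, and let $\nu$ be given by a prime divisor above $\GP$.
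\end{proof}

\subsection{\it Theorem} \label{mainthm} --- {\it In both cases {\rm (A)} and {\rm (B)}, we have $\delta(Z) \neq 0$. In particular, $Z$ is non-zero in $\Griff_1(C^n)$.}

\begin{proof}
Take $\nu$ as in Lemma~\ref{test}, with uniformizer $\varpi$, and put $r := \nu(t)$. Choose the bases of $W$ and $P_L$ in Section~\ref{local} over the valuation ring, with independent reductions. Scale $\kappa$ so that it is integral and $\bar{\kappa} \neq 0$. By (ii) and (\ref{rr}), the $\bar{A}_i$ span
\begin{equation*}
\bar{P}_L := \bar{\kappa} \cdot H^0(\omega_{\bar{D}} \otimes \bar{\MM}^{-1}).
\end{equation*}
We extend $\nu$ to polynomials and cochains by taking the minimum over their coefficients.

\medskip
\noindent {\it The vector $e$ has a pole.} --- As $\bar{L}$ is base point free, in (\ref{constant}) the factor $\rho(v)$ is a unit and the matrix is integral. By (iii) there is a non-zero section $\psi$ of $\omega_{\bar{D}} \otimes \bar{\MM}^{-2}$. For $v \in \bar{L}$, the element $\bar{\kappa}\psi v$ of $\bar{P}_L$ is divisible by $v$, so it pairs to zero with all the $\bar{w}_j$. Hence the determinant has positive valuation, and
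\begin{equation*}
m := \nu(e) < 0.
\end{equation*}
Let $\bar{e}$ be the reduction of $\varpi^{-m}e$. It generates $\bigwedge^p \bar{P}_L$.

\medskip
\noindent {\it The leading term of $d$.} --- We claim that for a cochain $\alpha$ over $E$,
\begin{equation} \label{estimate}
\nu(\alpha) \geq \mu \quad \Longrightarrow \quad \nu\Big(d\alpha - \frac{\mu}{r}\,\frac{dt}{t} \wedge \alpha\Big) > \mu - r.
\end{equation}
Consider the affine space over $k$ whose coordinates are the $b_i$ with $i \geq 4$ and the coefficients of a monic $v$. The valuation $\nu$ on $E(\PP^n)$ lies over its divisor $t = 0$, with ramification index $r$. At this divisor $\Delta$ is a unit, and the $\eta_{x^l}$ generate the same lattice as the differentials of the coordinates. So it suffices to check (\ref{estimate}) for a function. There it follows by expanding in powers of $t^{1/r}$.

By (\ref{base}) and interpolation, $dt = \eta_{\phi v}$ for an integral $\phi \in R_{2g - 2}$ with $\bar{\phi} \neq 0$. The reduction of $dt$ is therefore
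\begin{equation*}
\theta := \sum_i h_i\,(\bar{\phi}\bar{w}_i) + \lambda_0\,(\bar{\phi}\bar{u}_0) + \lambda_1\,(\bar{\phi}\bar{u}_1).
\end{equation*}

\medskip
\noindent {\it The leading term of $\delta(Z)$.} --- By (\ref{estimate}) and the properties of $\check{\partial}$ over the valuation ring, we can solve (\ref{zigzag}) over $E$ with $\nu(\alpha_i) \geq m - ir$. Let $\beta_i$ be the reduction of $t^i\varpi^{-m}\alpha_i$. Then
\begin{equation} \label{reduced}
\beta_0 = \frac{\bar{e}}{h_1 \cdots h_p}, \qquad \check{\partial}\beta_{i + 1} = \Big(\frac{m}{r} - i\Big)\,\theta \wedge \beta_i.
\end{equation}
Since $m < 0$, none of the factors $m/r - i$ is zero.

For $i = 0$, this says that $\theta \wedge \bar{e}$ lies in the ideal generated by the $h_i$. So $(\bar{\phi}\bar{u}_0) \wedge \bar{e} = (\bar{\phi}\bar{u}_1) \wedge \bar{e} = 0$, that is,
\begin{equation} \label{inclusion}
\bar{\phi}\bar{L} \subset \bar{P}_L.
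\end{equation}
It follows that (\ref{reduced}) has an explicit solution, in which the component of $\beta_i$ on $U_S$ is
\begin{equation*}
\pm\prod_{l = 0}^{i - 1}\Big(\frac{m}{r} - l\Big) \cdot h_S^{-1} \bigwedge_{j \notin S}(\bar{\phi}\bar{w}_j) \wedge \bar{e}, \quad \textrm{for } |S| = p - i.
\end{equation*}
By the exactness of $\check{\partial}$, the last terms of two solutions differ by an element of $\theta \wedge \mathscr{C}^{0, 2p - 1} = 0$. So $\beta_p$ is a non-zero multiple of
\begin{equation} \label{leading}
(\bar{\phi}\bar{w}_1) \wedge \cdots \wedge (\bar{\phi}\bar{w}_p) \wedge \bar{A}_1 \wedge \cdots \wedge \bar{A}_p.
\end{equation}

\medskip
\noindent {\it End of proof.} --- To see that (\ref{leading}) is non-zero, we must show that $\bar{\phi}w \in \bar{P}_L$ implies $w \in \bar{L}$. Since $\bar{L}$ is base point free, (\ref{inclusion}) gives $\bar{\phi} = \bar{\kappa}\psi$ for a non-zero section $\psi$ of $\omega_{\bar{D}} \otimes \bar{\MM}^{-2}$. If $\bar{\phi}w \in \bar{P}_L$, then $\psi w$ is a section of $\omega_{\bar{D}} \otimes \bar{\MM}^{-1}$. By (iii), $\psi$ is invertible at the singular points, so $w$ is a section of $\bar{\MM}$. By (ii), we get $w \in \bar{L}$.

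Hence $\delta(Z) \neq 0$. The last assertion follows from Proposition~\ref{alg}.
\end{proof}

\medskip
\section{\bf Independence and Prym varieties}
\medskip

\subsection{} From now on we are in case (A). There are $(2g + 1)!!$ pairings $z = \{z_1, \ldots, z_{2p}\}$ of the branch points. Each has $N$ pencils, and each pencil gives a cycle $Z$ up to sign.

Let $K := \overline{\QQ}(b_1, \ldots, b_{4p})$. Let $M_z$ be the $N$-dimensional $\QQ$-vector space generated by the pairs $(L, \rho)$ belonging to $z$, subject to $(L, -\rho) = -(L, \rho)$. It is a representation of ${\rm Gal}(\overline{K}/K)$ with finite image. We shall recover $z$ from the action of decomposition groups $G_{ij}$ at the divisors $b_i = b_j$.

\subsection{\it Lemma} \label{red} --- {\it If $n \geq 4$ and $b_i + b_j \notin z$, then $M_z$ is reducible under $G_{ij}$.}

\begin{proof}
On the divisor $b_i = b_j$ we may write $z_1 = b + b'$ and $z_2 = b + b''$. Consider the pencils in $\bigcap H_{z_l}$ over this divisor. If $b$ is not a base point of $L$, then $L$ and $b$ leave finitely many choices for $b'$ and $b''$. This locus has dimension at most $2p + 1 + (2p - 2)$. Otherwise $L = (x - b)L_1$, and this locus has dimension at most $(2p - 2) + 3 + (2p - 2)$. Both numbers equal $4p - 1$. So $\bigcap H_{z_l}$ is finite over the generic point of the divisor. Being a complete intersection, it is flat there, and each of its points is a limit of one of our $N$ pencils.

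Some of these limits have the base point $b$, by Lemma~\ref{count} for $n - 1$. The corresponding $L_1$ are algebraic over $z_3, \ldots, z_{2p}$, so they contain no multiple of $b' + b''$. On the other hand, the pencils containing a multiple of $b + b' + b''$ form a subvariety of codimension $2$ in $\Gr$, which meets $\bigcap_{l \geq 3} H_{z_l}$. So some limits do not have the base point $b$. This partition of the $N$ pencils is preserved by $G_{ij}$.
\end{proof}

\subsection{\it Lemma} \label{irr} --- {\it If $n \geq 4$ and $b_i + b_j \in z$, then $M_z$ is irreducible under $G_{ij}$.}

\begin{proof}
Specialize to the generic point of the divisor, where $z_1 = 2x_0$, say. Let $K_1$ be the residue field. By Lemma~\ref{count}, the $2N$ pairs $(L, \rho)$ remain distinct. So $G_{ij}$ acts through the Galois group of $K_1$, and it is transitive on the pencils by the same lemma.

For $z_l = b + b'$, write $v(z_l) := v(b)v(b')$. On $L$, the form $\prod_{l \geq 2} v(z_l)$ is a constant $c_L$ times a square, both defined over $K_1(L)$. The choice of $\rho$ amounts to the choice of $\sqrt{c_L}$. We claim that for $L \neq L'$,
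\begin{equation} \label{nonsquare}
c_Lc_{L'} \textrm{ is not a square in } K_1(L, L').
\end{equation}
Granting this, some Galois element fixes $L$ and $L'$ and acts on them by opposite signs. So an equivariant endomorphism of $M_z$ is diagonal. It is then scalar by transitivity, and the lemma follows.

The curves $\Gamma_L$ and $\Gamma_{L'}$ are integral and distinct, and both contain all the $z_l$. So $K_1$ is algebraic over $\overline{\QQ}(x_0, L, L')$. Counting transcendence degrees, we see that $(L, L')$ is generic in $H_{z_1} \times H_{z_1}$. Write $L = \langle u, v \rangle$, with $u$ a monic multiple of $z_1$. The other $n - 2$ roots of $u$ are algebraically independent over $\overline{\QQ}(x_0, L')$. Moreover, $v$ is a generic point of $\PP(W/u)$ over the algebraic closure $k'$ of $\overline{\QQ}(x_0, L', u)$.

As $v$ varies, the curves $\Gamma_{\langle u, v \rangle}$ cut out a linear system on $\Gamma_{L'}$. Its base points divide $u$, so $z_1$ is the only one. The associated map sends a chord of the rational normal curve of degree $n$ to its intersection with the hyperplane $u$. It is birational onto its image, because distinct chords can meet only on the curve. By the uniform position theorem (\cite{ACGH85}, Chapter~III, \S 1), the Galois group over $k'(L)$ of the moving intersection points is the full symmetric group. The points $z_2, \ldots, z_{2p}$ are among them.

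Let $a \neq x_0$ be a root of $u$. We specialize $v$ to the generic point of the hyperplane $v(a) = 0$, with local parameter $\varepsilon := v(a)$ in an affine chart. Then $\Gamma_L$ breaks into the line $a + \PP^1$ and a curve of degree $p - 1$. The line meets $\Gamma_{L'}$ in $p$ distinct points $a + a'$, with $u(a') \neq 0$. The residual curve meets $\Gamma_{L'}$ simply at $z_1$. Indeed, this holds even after imposing $v(x_0) = 0$. The only branch through $z_1$ is then the line $x_0 + \PP^1$, which is transversal to $\Gamma_{L'}$ since $x_0$ is a simple critical point of $L'$. There remain $p(p - 1) - 1$ distinct moving points, and this is at least $2p - 2$ because $p \geq 3$.

Let $k''$ be an algebraic closure of the residue field. Apart from $z_1$, all the points just listed are simple intersections and reduced divisors. By Hensel's lemma and the symmetric Galois group, we can embed $k'K_1(L)$ in $k''(\!(\varepsilon)\!)$ so that $z_2$ reduces to a point $a + a'$, while $z_3, \ldots, z_{2p}$ reduce to moving points.

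Up to squares, $c_{L'}$ is $\prod_{l \geq 2} w(z_l)$ for a general $w \in L'$, which is a unit. Similarly $c_L$ is $\prod_{l \geq 2} u(z_l)$, where only $u(z_2)$ is not a unit. Write $z_2 = b + b'$ with $b$ reducing to $a$. To first order, the equation $u(b)v(b') = v(b)u(b')$ reads
\begin{equation*}
(b - a)\big(u'(a)v(a') - v'(a)u(a')\big) = \varepsilon\,u(a').
\end{equation*}
The second factor on the left is a unit, as $v$ is generic in the hyperplane. So $u(z_2)$ has valuation $1$, which proves (\ref{nonsquare}).
\end{proof}

\subsection{\it Theorem} \label{indep} --- {\it In case {\rm (A)} with $n \geq 4$, the $(2g + 1)!! \cdot N$ cycles $Z$ are linearly independent in $\Griff_1(C^n)$.}

\begin{proof}
By Lemmas~\ref{red} and \ref{irr}, the representations $M_z$ are irreducible and pairwise non-isomorphic. The kernel of $\bigoplus_z M_z \to \Griff_1(C^n)$ is a subrepresentation, since automorphisms of $\CC$ over $K$ preserve algebraic equivalence. So it is a sum of some of the $M_z$. By Theorem~\ref{mainthm}, it contains none of them.
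\end{proof}

\subsection{\it Proof of the theorem in the introduction} --- Part (ii) is case (B) of Theorem~\ref{mainthm}. For part (i), take $n = s + 2$. Theorems~\ref{mainthm} and \ref{indep} and Proposition~\ref{jac} give the result for $c = g - 1$.

For the other codimensions we use the $\mathfrak{sl}_2$-action on $\CH(J)$ ({\it cf.}~\cite{Pol07}), which descends modulo algebraic equivalence. Its raising operator is, up to sign, the product with the theta divisor, and $\CH^c_{(s)}(J)$ has weight $2c - s - g$. Since $\Griff^g(J) = 0$, the space $\Griff^{g - 1}_{(s)}(J)$ consists of highest weight vectors of weight $s - 1$. So for $0 \leq i \leq s - 1$, the $i$-th power of the lowering operator embeds it in $\Griff^{g - 1 - i}_{(s)}(J)$. \qed

\subsection{\it Proof of the corollary} --- Take $n = s + 2$ and fix a pairing $z$. Let $D_0$ be the corresponding nodal curve, and let $\widetilde{D}_0$ be obtained from $C$ by gluing the Weierstrass points in the same pairs. The involution $\iota$ of $\widetilde{D}_0$ fixes exactly the nodes and does not exchange their branches. By \cite{Bea77}, \S\S 3 and 6, the cover $\widetilde{D}_0 \to D_0$ deforms to \'etale double covers, and the Prym varieties form an Abelian scheme. Choose such a deformation $\widetilde{\mathscr{D}} \to \mathscr{D}$ over $\CC[\![\varepsilon]\!]$, with $\widetilde{\mathscr{D}}$ regular and with generic fiber generic in moduli. Let $\mathscr{P}$ be its Prym scheme. Pulling back line bundles to $C$ gives a homomorphism $\mathscr{P}_0 \to J$.

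The rational map $\widetilde{\mathscr{D}} \dashrightarrow \mathscr{P}$ given by $x \mapsto \OO(2x - 2\iota x)$ is a morphism, because its source is regular (\cite{BLR90}, \S 8.4). Summing, we get a morphism $\Sigma \colon \widetilde{\mathscr{D}}^n \to \mathscr{P}$.

Each of the $N$ line bundles $\MM$ on $D_0$ has $h^0(\MM) = 2$, by Lemma~\ref{conormal} and (\ref{rr}), and is isolated in $W^1_n(D_0)$. The relative $W^1_n$ is determinantal, so it has dimension at least $1$ at these points. After a finite base change, our $N$ pencils therefore extend to finite maps $\mathscr{D} \to \PP^1$. On the generic fiber they give all $N = N_s$ pencils of degree $n$.

For each of them, consider the preimages of $V_0$ and $V_1$ in the $n$-th power of the generic fiber of $\widetilde{\mathscr{D}}$. They are stable under $\ker\chi$ and exchanged by the other elements of $G$. Their closures in $\widetilde{\mathscr{D}}^n$ are finite over the relative $\PP^1$. Together they form a $G$-torsor near the generic point of its special fiber. So they specialize to the images of $V^+$ and $V^-$, in some order.

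Push their difference forward by $\Sigma$. On the generic fiber we get $n!\,[4]_*\big([V_0] - [V_1]\big)$ modulo algebraic equivalence. On the special fiber we get a cycle whose image in $J$ is $\pm[4]_*\sigma_*Z$. Specialization preserves algebraic equivalence, and $[4]_*$ is bijective with $\QQ$-coefficients. So any relation among the classes $[V_0] - [V_1]$ gives one among the classes $\sigma_*Z$. We conclude by Theorems~\ref{mainthm} and \ref{indep} and Proposition~\ref{jac}. \qed

\begin{thebibliography}{ACGH85}

\bibitem[Ara12]{Ara12} M.~Arap, {\it Algebraic cycles on Prym varieties}, Math. Ann. 353 (2012), 707--726.

\bibitem[AV12]{AV12} M.~Arap and R.~Varley, {\it On algebraic equivalences among the 27 Abel-Prym curves on a generic abelian 5-fold}, arXiv:1206.6517.

\bibitem[ACGH85]{ACGH85} E.~Arbarello, M.~Cornalba, P.~Griffiths and J.~Harris, {\it Geometry of algebraic curves I}, Springer, 1985.

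\bibitem[Bea77]{Bea77} A.~Beauville, {\it Prym varieties and the Schottky problem}, Invent. Math. 41 (1977), 149--196.

\bibitem[Bea82]{Bea82} A.~Beauville, {\it Sous-vari\'et\'es sp\'eciales des vari\'et\'es de Prym}, Compositio Math. 45 (1982), 357--383.

\bibitem[BLR90]{BLR90} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, {\it N\'eron models}, Springer, 1990.

\bibitem[Cer83]{Cer83} G.~Ceresa, {\it $C$ is not algebraically equivalent to $C^-$ in its Jacobian}, Ann. of Math. 117 (1983), 285--291.

\bibitem[Cle83]{Cle83} H.~Clemens, {\it Homological equivalence, modulo algebraic equivalence, is not finitely generated}, Publ. Math. IH\'ES 58 (1983), 19--38.

\bibitem[CG93]{CG93} E.~Colombo and B.~van Geemen, {\it Note on curves in a Jacobian}, Compositio Math. 88 (1993), 333--353.

\bibitem[Dra26]{Dra26} L.~Drakengren, {\it A nonvanishing zero-cycle on the $n$-fold product of a very general curve}, arXiv:2612.34303.

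\bibitem[ElZ78]{ElZ78} F.~El Zein, {\it Complexe dualisant et applications \`a la classe fondamentale d'un cycle}, M\'em. Soc. Math. France 58 (1978).

\bibitem[Fak96]{Fak96} N.~Fakhruddin, {\it Algebraic cycles on generic abelian varieties}, Compositio Math. 100 (1996), 101--119.

\bibitem[GG03]{GG03} M.~Green and P.~Griffiths, {\it An interesting 0-cycle}, Duke Math. J. 119 (2003), 261--313.

\bibitem[K\"un94]{Kun94} K.~K\"unnemann, {\it On the Chow motive of an abelian scheme}, in: Motives, Proc. Sympos. Pure Math. 55, Part 1 (1994), 189--205.

\bibitem[Nor89]{Nor89} M.~Nori, {\it Cycles on the generic abelian threefold}, Proc. Indian Acad. Sci. Math. Sci. 99 (1989), 191--196.

\bibitem[Nor93]{Nor93} M.~Nori, {\it Algebraic cycles and Hodge theoretic connectivity}, Invent. Math. 111 (1993), 349--373.

\bibitem[Pol07]{Pol07} A.~Polishchuk, {\it Lie symmetries of the Chow group of a Jacobian and the tautological subring}, J. Algebraic Geom. 16 (2007), 459--476.

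\bibitem[Sai80]{Sai80} K.~Saito, {\it Theory of logarithmic differential forms and logarithmic vector fields}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 27 (1980), 265--291.

\bibitem[Sch00]{Sch00} C.~Schoen, {\it The Chow group modulo $l$ for the triple product of a general elliptic curve}, Asian J. Math. 4 (2000), 987--996.

\bibitem[Tav14]{Tav14} M.~Tavakol, {\it Tautological classes on the moduli space of hyperelliptic curves with rational tails}, arXiv:1406.7403.

\bibitem[Voi13]{Voi13} C.~Voisin, {\it Infinitesimal invariants for cycles modulo algebraic equivalence and 1-cycles on Jacobians}, arXiv:1304.4095.

\bibitem[Yin13]{Yin13} Q.~Yin, {\it On a result of Green and Griffiths}, arXiv:1302.6378.

\end{thebibliography}

\end{document}
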